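# Real symplectic singularities are complex

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the dilation action on the canonical cone of any symplectic singularity extends to a continuous semi-algebraic action of the quaternion group $\mathbb H^*$. In particular, the canonical torus has rank one, as conjectured by Namikawa and Odaka. We then extend Cartan's classification of real forms from Lie algebras to all these cones. It follows that the real locus of any symplectic singularity defined over $\mathbb R$ is locally semi-algebraically homeomorphic to a complex variety. We also prove the conjecture of Chen and Nadler that their real–symmetric homeomorphism exists for every reductive Lie algebra.

## 1. Introduction

### 1.1. Previous results

Let $G_{\mathbb R}$ be a real form of a connected complex reductive group $G$. Write $\eta$ for its conjugation and $\theta$ for a Cartan involution. Put $K=G^\theta$, $K_{\mathbb R}=K\cap G_{\mathbb R}$ and $\mathfrak p=\mathfrak g^{-\theta}$.

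The Kostant–Sekiguchi correspondence [Se] matches the nilpotent $G_{\mathbb R}$-orbits in $\mathfrak g_{\mathbb R}$ with the nilpotent $K$-orbits in $\mathfrak p$. Corresponding orbits are diffeomorphic (Vergne [Ve]), and the closure orders agree (Barbasch–Sepanski [BS]). For classical $\mathfrak g$, Chen and Nadler [CN] lifted the correspondence to a homeomorphism, defined on all elements with real eigenvalues. They conjectured the same in exceptional types. They also proved analogues for quiver varieties [CN] and affine Grassmannians [CN2].

The proof in [CN] uses an $\mathrm{Sp}(1)$-action inherited from a presentation as a hyperkähler quotient of a vector space. We construct such an action for every symplectic singularity.

A normal complex variety has *symplectic singularities*, in Beauville's sense, if its smooth locus carries an algebraic symplectic form that extends regularly to a resolution.

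**Definition 1.1.** A *hyperkähler cone* consists of the following data.

1. An affine variety $X=\operatorname{Spec}R$ of dimension $m=2n$ with symplectic singularities, a grading $R=\bigoplus_{d\in\mathbb R_{\ge0}}R_d$ with $R_0=\mathbb C$, and a symplectic form $\sigma$ of weight $2$ on $M=X^{\rm reg}$. Write $o$ for the vertex, and let $t\in\mathbb C$ act on $R_d$ by $e^{dt}$.
2. A plurisubharmonic (psh) function $\rho:X\to[0,\infty)$, smooth on $M$, which this action multiplies by $|e^t|^2$. The function $\log\rho$ must be locally bounded on $X\setminus\{o\}$.

We require that $i\partial\bar\partial\rho=\omega_I$ and $\sigma=\omega_J+i\omega_K$ for a hyperkähler metric $g$ on $M$.

The best previous general result is the following. It is due to Odaka [Od, Corollary 1.3], and follows work of Namikawa–Odaka [NO] and Xu–Zhuang's proof of Kaledin's conjecture [XZ3]. The potential is the weak Calabi–Yau cone potential of [Li, Theorem 2.9].

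**Theorem 1.2.** *Every symplectic singularity is analytically isomorphic to the vertex of a hyperkähler cone whose degree valuation minimizes the normalized volume.*

The metric gives only an infinitesimal $\mathfrak{sp}(1)$-action on the incomplete manifold $M$, and the weights could a priori be irrational. Namikawa and Odaka conjectured that the torus generated by the grading has rank one. They proved this, with an $\mathbb H^*$-action, in several cases, including isolated singularities and singularities of smoothable projective symplectic varieties with $b_2\ge6$ [NO]. Xu and Zhuang [XZ2, §3.2] ask further that the form have weight $1$ or $2$ for the effective $\mathbb C^*$-action, and that $R$ have a quaternionic structure. To my knowledge these questions were open in general.

### 1.2. New results

**Theorem A.** *The grading of a hyperkähler cone $X$ is by integers. The resulting $\mathbb C^*$-action extends to an action of $\mathbb H^*$ with the following properties.*

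1. *The action map $\mathbb H^*\times X\to X$ and the potential $\rho$ are continuous and semi-algebraic.*
2. *The action preserves $M$ and is real analytic there. The group $\mathrm{Sp}(1)$ acts by isometries that rotate the complex structures. The element $j$ acts antiregularly, and $j^*\sigma=\bar\sigma$.*
3. *The action commutes with every graded automorphism preserving $\sigma$ and $\rho$.*

**Corollary 1.3.** *The normalized volume of a symplectic singularity of dimension $2n$ is minimized by a divisor, whose log discrepancy is $n$ or $2n$. The canonical torus has rank one, and $\sigma$ has weight $1$ or $2$ for it. The ring $R$ has an antilinear graded Poisson automorphism whose square is $(-1)^d$ on $R_d$.*

*Proof.* Apply Theorems 1.2 and A. The greatest common divisor $e$ of the weights divides the weight $2$ of $\sigma$. The divisor $\operatorname{Proj}R$ has log discrepancy $2n/e$. The automorphism is $f\mapsto\overline{f\circ j}$. ∎

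Let $\mathbf A$ be the group of graded automorphisms of $X$ preserving $\sigma$, and let $\mathbf A_c\subset\mathbf A$ be the stabilizer of $\rho$. A *real structure* is a graded antiregular involution $\eta$ with $\eta^*\sigma=\bar\sigma$. An *antisymplectic involution* is a graded regular involution $\theta$ with $\theta^*\sigma=-\sigma$. Below, $-1,i,j$ act through Theorem A.

**Theorem B.** *Let $X$ be a hyperkähler cone. The maps $\kappa\mapsto\eta=j\kappa$ and $\kappa\mapsto\theta=i\kappa$ induce bijections of conjugacy classes*
$$\{\text{real structures}\}/\mathbf A\ \longleftarrow\ \{\kappa\in\mathbf A_c:\kappa^2=-1\}/\mathbf A_c\ \longrightarrow\ \{\text{antisymplectic involutions}\}/\mathbf A .$$
*The quaternion $(i+j)/\sqrt2$ conjugates $\eta$ to $\theta$ and gives a semi-algebraic homeomorphism*
$$X^\eta\xrightarrow{\ \sim\ }X^\theta .$$
*This homeomorphism is equivariant for $\mathbb R_{>0}$ and for the centralizer of $\kappa$ in $\mathbf A_c$. It restricts to a real analytic isomorphism $M^\eta\to M^\theta$.*

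**Theorem C.** *Let $Y$ be a variety over $\mathbb R$ whose complexification has a symplectic singularity at $y\in Y(\mathbb R)$. Then the germ $(Y(\mathbb R),y)$ is semi-algebraically homeomorphic to the germ of a complex algebraic cone. This cone is the fixed locus of an antisymplectic involution of the hyperkähler cone of $(Y_{\mathbb C},y)$.*

For example, the real $D_4$ surface $x^2=yz(y+z)$ consists of three topological planes meeting at a point. So does the complex curve $x=yz(y+z)=0$.

Return to Lie algebras. Let $\chi:\mathfrak g\to\mathfrak g/\!/G$ be the adjoint quotient, and let $\mathfrak a_{\mathbb R}\subset\mathfrak p\cap\mathfrak g_{\mathbb R}$ be maximal abelian. As in [CN], put
$$\mathfrak g'=\chi^{-1}(\chi(\mathfrak a_{\mathbb R})),\qquad \mathfrak g'_{\mathbb R}=\mathfrak g'\cap\mathfrak g_{\mathbb R},\qquad\mathfrak p'=\mathfrak g'\cap\mathfrak p .$$

**Theorem D (the Chen–Nadler conjecture).** *For every reductive $\mathfrak g$ there is a continuous family of $K_{\mathbb R}\times\mathbb R_{>0}$-equivariant involutions $\alpha_a$ of $\mathfrak g'$, $0\le a\le1$, with $\alpha_0=\eta$ and $\alpha_1=-\theta$. Each $\alpha_a$ preserves the fibres of $\chi$ and takes $G$-orbits real analytically to $G$-orbits.*

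*There is also a $K_{\mathbb R}\times\mathbb R_{>0}$-equivariant homeomorphism $\mathfrak g'_{\mathbb R}\to\mathfrak p'$ commuting with $\chi$. It restricts to real analytic isomorphisms from $G_{\mathbb R}$-orbits to $K$-orbits, and it induces the Kostant–Sekiguchi correspondence.*

In the construction of [CN], $t\in\mathbb R^\times$ acts by $t^2$, so this is the same equivariance. Equivariance for $x\mapsto-x$ is impossible: for $\mathfrak{sl}_2(\mathbb R)$ it exchanges the two real nilpotent half-cones but preserves each nilpotent line in $\mathfrak p$.

The applications in [CN, §1.2] use the classical-type hypothesis only through this homeomorphism. They therefore hold in all types. They include the equivalence of the real and symmetric equivariant derived categories, parity vanishing for the intersection cohomology of real nilpotent orbit closures, and the Chen–Vilonen–Xue conjecture identifying Grinberg's nearby cycles with the real Springer sheaf.

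**Scope.** Theorem 1.2 is used only for Corollary 1.3 and Theorem C. The proof of Theorem D is independent of the rest. For a general cone, I prove that $\mathbb H^*$ preserves the open symplectic leaf, but I do not prove that it preserves each smaller leaf.

The main step is to integrate the $\mathfrak{sp}(1)$-action. We show that regular functions have bounded gradient, and that the logarithm of the ideal of the singular locus has finite Dirichlet energy. On a two-dimensional slice of an orbit, these two properties prevent the slice from reaching the singular locus.

## 2. A gradient estimate

Embed $X\subset\mathbb C^N$ by homogeneous generators $z_1,\dots,z_N$. Boundedness of sets refers to this embedding. A set is bounded exactly when $\rho$ is bounded on it.

The metric $g$ is Ricci-flat, hence real analytic. Its volume form $dV$ is a constant multiple of $\sigma^n\wedge\bar\sigma^n$. The generator $\mathcal E$ of real dilations satisfies the usual cone identities
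$$\mathcal E=\nabla\rho,\qquad\nabla\mathcal E=\mathrm{id},\qquad|\nabla\rho|^2=2\rho,\qquad\Delta\rho=2m.\tag{2.1}$$
Integrals of functions are taken over $M$ against $dV$. A function has *finite energy* if its gradient is square integrable on bounded subsets of $M$. A *radial cutoff* is a function $b=b_0(\rho)$ with $0\le b_0\in C_c^\infty(\mathbb R)$. By (2.1), $\nabla b$ and $\Delta b$ are bounded.

Choose a tuple $h$ of polynomials whose zero set in $X$ is $X\setminus M$. Put
$$\phi=\log|h|^2,\qquad\phi_\epsilon=\log(|h|^2+\epsilon).$$
Since $dV$ extends smoothly to a resolution, $1+\phi^2$ is integrable on bounded sets.

Fix a smooth $\vartheta:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,\frac13]$ and to $0$ on $[\frac23,\infty)$. For $w$ smooth and $\zeta$ compactly supported in $M$, integration by parts gives
$$\int\zeta^2|\nabla w|^2\le-2\int\zeta^2w\,\Delta w+4\int w^2|\nabla\zeta|^2.\tag{2.2}$$
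If $w\ge0$ is locally Lipschitz and subharmonic, the inequality holds without the first term on the right. In that case it suffices that $\zeta w$ have compact support.

**Lemma 2.1.** *(a) The function $\phi$ has finite energy.*

*(b) Let $w\ge0$ be smooth, bounded and subharmonic on $M\cap\{\rho<c\}$. Let $b$ be a radial cutoff supported there. Then $\int b\,\Delta w\le\int w\,\Delta b$.*

*Proof.* The singular locus has complex codimension at least two. By [De, III.4.5 and III.4.9], the currents $(1+|\phi_\epsilon|)[X]$ and $(1+|\phi_\epsilon|)\,dd^c\phi_\epsilon\wedge[X]$ have locally uniformly bounded mass as $\epsilon\to0$.

For $T$ closed and positive, $v\le 0$ psh and $u$ bounded psh, the Chern–Levine–Nirenberg inequality [DS, Appendix A.3] bounds the mass of $v\,(dd^cu)^p\wedge T$ on a compact set by a constant times the mass of $vT$ on a neighbourhood. Apply it to local bounded psh extensions of $\rho$. With $\Theta=(dd^c\rho)^{m-1}\wedge[X]$, we obtain
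$$\int_B(1+|\phi_\epsilon|)\,\big(dd^c\phi_\epsilon+dd^c|z|^2\big)\wedge\Theta\le C_B\tag{2.3}$$
for every bounded $B$. In particular, $\int_B|\phi_\epsilon|\,\Delta\phi_\epsilon$ is bounded uniformly in $\epsilon$.

For $0\le\nu\in C_c^\infty(\mathbb C^N)$, (2.3) gives
$$2\int\nu\,d\phi_\epsilon\wedge d^c\phi_\epsilon\wedge\Theta=\int\phi_\epsilon^2\,dd^c\nu\wedge\Theta-2\int\nu\,\phi_\epsilon\,dd^c\phi_\epsilon\wedge\Theta=O(|\log\epsilon|).$$
Set $\zeta_\epsilon=\vartheta(\phi_\epsilon/\log\epsilon)$. These functions vanish near $X\setminus M$ and tend to $1$ on $M$. By the last estimate, $\int_B|\nabla\zeta_\epsilon|^2\to0$ for every bounded $B$.

For (a), apply (2.2) with $w=\phi_\epsilon$ and $\zeta=b\zeta_{\epsilon'}$, and let $\epsilon'\to0$. This gives
$$\int b^2|\nabla\phi_\epsilon|^2\le2\int b^2|\phi_\epsilon|\,\Delta\phi_\epsilon+4\int\phi_\epsilon^2|\nabla b|^2\le C.$$
Now let $\epsilon\to0$ and use Fatou's lemma.

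For (b), the same use of (2.2), with a slightly larger radial cutoff, shows that $\nabla w$ is square integrable on the support of $b$. Hence
$$\int\zeta_\epsilon(b\,\Delta w-w\,\Delta b)=-\int\langle\nabla\zeta_\epsilon,\ b\nabla w-w\nabla b\rangle\longrightarrow0.$$
Fatou's lemma finishes the proof. ∎

The next proof adapts the second-difference method of Bedford and Taylor [BT], with Hamiltonian flows in place of translations.

**Lemma 2.2.** *For $f\in R$, the tensor $\nabla df$ is square integrable on bounded sets.*

*Proof.* By normality, the Hamiltonian vector field $V$ of $f$ is a derivation of $R$. Lift it to a polynomial vector field on $\mathbb C^N$. On any bounded set, its complex flow $\Phi_t$ exists for small $|t|$. The flow preserves $X$, $M$ and $dV$. Define
$$w_s=\frac1{s^2}\left(\frac1{2\pi}\int_0^{2\pi}\rho\circ\Phi_{se^{i\alpha}}\,d\alpha-\rho\right).$$
This function is smooth on $M$ and bounded for each fixed $s$. It is nonnegative because $\rho$ is psh.

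The Kähler forms $\Phi_t^*\omega_I$ and $\omega_I$ have the same volume form. The arithmetic–geometric mean inequality therefore gives $\Delta(\rho\circ\Phi_t)\ge\Delta\rho$. Thus $w_s$ is subharmonic.

For $0\le\nu\in C_c^\infty(\mathbb C^N)$, invariance of $dV$ and Taylor's formula give
$$\int\nu\,w_s=\int\frac{\rho}{s^2}\left(\frac1{2\pi}\int_0^{2\pi}\nu\circ\Phi_{-se^{i\alpha}}\,d\alpha-\nu\right)\le C,$$
with $C$ independent of $s$. By Lemma 2.1(b), $\int b\,\Delta w_s$ is also bounded independently of $s$.

As $s\to0$, $w_s$ converges in $C^2_{\rm loc}(M)$ to $\partial\bar\partial\rho(V,\bar V)$. Since $g$ is hyperkähler, this limit is a positive constant times $|df|^2$. Fatou's lemma gives $\int b\,\Delta|df|^2<\infty$. Finally, Bochner's formula gives $\Delta|df|^2=2|\nabla df|^2$. ∎

**Proposition 2.3.** *For $f\in R$, the function $|df|_g$ is bounded on bounded subsets of $M$.*

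*Proof.* Put $W=\sum_r|dz_r|^2>0$. Then $\Delta|z|^2=2W$. The Chern–Lu inequality gives $\Delta\log W\ge0$, since $M$ is Ricci-flat and $\mathbb C^N$ is flat. On $\{\rho<1\}$ set
$$Q=\log W+|z|^2+2\log(1-\rho).$$
By (2.1),
$$\Delta Q\ge2W-\frac{4m+4}{(1-\rho)^2}.$$
So $\Delta Q\ge0$ wherever $Q\ge C_0:=\log(2m+2)+\sup_{\rho\le1}|z|^2$. Hence $w=\max(Q-C_0,0)$, extended by zero to $\{\rho\ge1\}$, is locally Lipschitz and subharmonic on $M$.

Let
$$\psi=\log(1+W)+\sup_{\rho\le1}\phi-\phi.$$
By Lemmas 2.1(a) and 2.2, $\psi$ has finite energy. On $\{\rho\le1\}$ we have $w\le\psi$, and the sets $\{\rho\le1,\ \psi\le L\}$ are compact in $M$. Apply (2.2) with $\zeta=\vartheta(\psi/L)$:
$$\int\zeta^2|\nabla w|^2\le4\int w^2|\nabla\zeta|^2\le C\int_{\{\rho\le1,\ \psi\ge L/3\}}|\nabla\psi|^2 .$$
The right side tends to zero as $L\to\infty$. Since $M$ is connected, $w$ is constant, so $w=0$.

Thus $W$ is bounded on $\{\rho\le\frac12\}$. Homogeneity of the $z_r$ and the chain rule finish the proof. ∎

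## 3. Almost every orbit is complete

Let $\mathbb H$ act on $TM$ through $I,J,K$, and put $\xi_a=a\mathcal E$ for $a\in\mathbb H$. By (2.1),
$$\nabla\xi_a=a,\qquad[\xi_a,\xi_{a'}]=-\xi_{[a,a']}.$$
For $a\in\mathbb C$, the field $\xi_a$ is complete, and its flow is the given action of $\mathbb C$. For imaginary $a$, it is a Killing field preserving $\rho$. Its time-one map $P_a$, where defined, conjugates the complex structures by $e^a$.

The vector fields $(aq,\xi_a(x))$ span an involutive distribution on $\mathbb H^*\times M$. Let $\Lambda_x$ be the leaf through $(1,x)$. Its projection to $\mathbb H^*$ is a local diffeomorphism, and it contains $(e^a,P_ax)$ whenever $P_ax$ is defined.

**Lemma 3.1.** *For almost every $x\in M$, the point $P_ax$ is defined for all $a$ in the plane $\mathbb Cj$.*

*Proof.* Let $\Omega_x\subset\mathbb Cj$ be the open star-shaped set on which $p_x(a)=P_ax$ is defined. Since $(e^a,p_x(a))\in\Lambda_x$, we have $dp_x(v)=\xi_c$, where $ce^a=d\exp_a(v)$. As $|c|\le|v|$, it follows that
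$$\|dp_x\|\le\sqrt{2\rho(x)}.\tag{3.1}$$

Each $P_a$ is injective on its domain and preserves $dV$ and $\rho$. For every $L$, Fubini's theorem and Lemma 2.1(a) therefore give
$$\int_{\{\rho<L\}}\int_{\Omega_x\cap\{|a|<L\}}|\nabla\phi|^2(P_ax)\,da\,dV(x)\le\pi L^2\int_{\{\rho<L\}}|\nabla\phi|^2<\infty.$$
By (3.1), for almost every $x$ the function $\phi\circ p_x$ has finite Dirichlet integral on every bounded part of $\Omega_x$. Fix such an $x$.

Suppose $\Omega_x\ne\mathbb Cj$. Choose $a_0\notin\Omega_x$ of least norm, and let $D=\{|a|<|a_0|\}$. As $t\uparrow1$, the trajectory $p_x(ta_0)$ leaves every compact subset of $M$ but stays bounded. Hence $h\to0$ along it.

By Proposition 2.3 and (3.1), $h\circ p_x$ is Lipschitz on $D$. Consequently
$$e^{-\phi(p_x(a))}=|h(p_x(a))|^{-2}\ge C^{-1}|a-a_0|^{-2},$$
which is not integrable on $D$. But $\phi\circ p_x$ lies in $W^{1,2}(D)$, and $D$ is a two-dimensional disc. Trudinger's inequality then says that $e^{-\phi\circ p_x}$ is integrable. This is a contradiction. ∎

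Put $\bar D=\{a\in\mathbb Cj:|a|\le\pi/2\}$, and let $M^0$ be the set of $x$ with $\bar D\subset\Omega_x$. This set is open, and it is dense by Lemma 3.1.

**Proposition 3.2.** *The grading is by integers, and the fields $\xi_a$ integrate to an action of $\mathbb H^*$ on $M^0$.*

*Proof.* Let $x\in M^0$. For $a=\frac\pi2e^{i\alpha}j$ we have $e^a=e^{i\alpha}j$. Thus $\alpha\mapsto(e^a,P_ax)$ is a closed curve in $\Lambda_x$ over the circle $\alpha\mapsto e^{i\alpha}j$. Its $M$-component is therefore an integral curve of $\xi_i$.

It follows that $2\pi i\in\mathbb C$ fixes the nonempty open set $P_{\pi j/2}(M^0)$ pointwise. So $e^{2\pi id}=1$ whenever $R_d\ne0$, and $\mathbb C^*$ acts on $X$.

The map $\mathbb C^*\times\bar D\to\mathbb H^*$, $(t,a)\mapsto te^a$, is proper and surjective. Its only identifications occur at boundary points $a=\frac\pi2e^{i\alpha}j$, where it depends only on $te^{i\alpha}$. By the first paragraph, $t\cdot P_ax$ respects these identifications. We obtain a continuous map
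$$\ell_x:\mathbb H^*\to M,\qquad\ell_x(te^a)=t\cdot P_ax,$$
whose graph lies in $\Lambda_x$. Thus $\ell_x$ is smooth and satisfies
$$\ell_x(1)=x,\qquad (d\ell_x)_q(aq)=\xi_a.\tag{3.2}$$

Conversely, a global solution of (3.2) is unique, and its existence implies $x\in M^0$. The map $q'\mapsto\ell_x(q'q)$ is such a solution with initial value $\ell_x(q)$. Hence $q\cdot x=\ell_x(q)$ defines an action on $M^0$. ∎

## 4. Proof of Theorem A

Identify $\mathbb H$ with $\mathbb C^2$ by $q=u+vj$. By (3.2), $\ell_x$ is holomorphic and $\mathbb C^*$-equivariant. For $f\in R_d$, Hartogs' theorem gives
$$f\big((u+vj)\cdot x\big)=\sum_{s=0}^df_s(x)\,u^{d-s}v^s\qquad(x\in M^0).\tag{4.1}$$
The coefficients have three properties.

- **Each $f_s$ extends real analytically to $M$.** Differentiating (4.1) at $q=1$ expresses $f_s$ as a fixed noncommutative polynomial in the $\xi_a$, applied to $f$.
- **Both $f_s$ and $|df_s|$ are bounded on bounded sets.** On the dense set $M^0$, $f_s$ is a fixed linear combination of functions $f\circ q$ with $q\in\mathrm{Sp}(1)$. These $q$ are isometries preserving $\rho$, so Proposition 2.3 applies.
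- **The conjugate of $f_d=f\circ j$ belongs to $R_d$.** It is holomorphic on $M^0$, hence on $M$. It extends to $X$ by normality, and it is homogeneous. So $j$ extends to an antiregular self-map of $X$.

Let $\mathcal L$ be the affine variety of $\mathbb C^*$-equivariant morphisms $\mathbb C^2\to X$. By density, (4.1) defines a real analytic map $\ell:M\to\mathcal L$, $x\mapsto\ell_x$.

### Step 1. The maps $\ell$ and $\rho$ are semi-algebraic on $M$

This step uses rigidity of twistor lines, as in Biquard's work on coadjoint orbits [Bi2]. Consider the real algebraic set
$$\Sigma=\{l\in\mathcal L:l(j)=j\cdot l(1)\}$$
and its projection $l\mapsto l(1)$ to $X$. We claim that $\ell_x$ is isolated in its fibre for every $x\in M^0$.

The fibre is a complex algebraic set. A Zariski tangent vector to it at $\ell_x$ gives a holomorphic section $S$ of $\ell_x^*TM$ over $\mathbb C^2\setminus\{0\}$. This section vanishes at $1$ and at $j$. Equivariance gives $|S(tq)|=t|S(q)|$ for $t>0$.

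Since $\nabla\xi_a$ is parallel, the curvature satisfies $\mathrm{Rm}(\cdot,\cdot)\xi_a=0$. By the symmetries of curvature, $\mathrm{Rm}(\xi_a,\cdot)=0$. So $\ell_x^*TM$ is flat. As $\mathbb C^2\setminus\{0\}$ is simply connected, it has a parallel unitary frame.

In this frame $S$ is holomorphic and $O(|q|)$, hence linear. It vanishes on a basis of $\mathbb C^2$, so $S=0$. This proves the claim.

The points of $\Sigma$ that are isolated in their fibres form a semi-algebraic set of dimension at most $2m$. Its closure has the same dimension and contains $\ell(M)$. Cover $M$ by finitely many connected Nash charts. In each chart, every real component of $\ell$ is analytic and satisfies a nonzero polynomial equation. It is therefore semi-algebraic [BCR, Proposition 8.1.8].

The field $\xi_j$ has components $\xi_j(z_r)=(z_r)_1$, so it is semi-algebraic. Since $\sigma(\mathcal E,\xi_j)=|\mathcal E|^2=2\rho$, the function $\rho|_M$ is semi-algebraic too.

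### Step 2. The potential is continuous on $X$

Let $x\in X$, and let $c$ be a cluster value of $\rho|_M$ at $x$. The Nash curve selection lemma [BCR, Proposition 8.1.13] gives a real analytic arc $\gamma$ with $\gamma(0)=x$, with $\gamma(t)\in M$ for small $t>0$, and with $\rho(\gamma(t))\to c$ as $t\downarrow0$.

The power series of $\gamma$ defines a holomorphic disc in $X$, on which $\rho$ is subharmonic. A segment in the plane is non-thin at its endpoint. Hence
$$c=\limsup_{t\downarrow0}\rho(\gamma(t))=\rho(x).$$
So $\rho$ is the continuous extension of $\rho|_M$. It is therefore semi-algebraic, and it is locally Hölder by the Łojasiewicz inequality.

### Step 3. The map $\ell$ extends continuously to $X$

Let $w$ be the real or imaginary part of some $f_s$. Its gradient bound says that
$$i\partial w\wedge\bar\partial w\le C\,i\partial\bar\partial\rho\tag{4.2}$$
on bounded subsets of $M$. Pull $w$ and $\rho$ back to a projective resolution $\pi:\tilde X\to X$ that is an isomorphism over $M$. Put $E=\pi^{-1}(X\setminus M)$.

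We first use a Morrey estimate, as in [YL]. Work in a coordinate ball of $\tilde X$, with Euclidean gradient $\nabla_0$, Laplacian $\Delta_0$ and measure. For concentric small balls $B_t\subset B_{2t}$, (4.2) and Step 2 give
$$\int_{B_t\setminus E}|\nabla_0w|^2\le C\int_{B_t}\Delta_0\rho\le Ct^{2m-2}\operatorname{osc}_{B_{2t}}\rho\le Ct^{2m-2+\alpha}$$
for some $\alpha>0$, locally uniformly in the centre. The set $E$ has real codimension at least two, so $w\in W^{1,2}_{\rm loc}(\tilde X)$. By Morrey's Dirichlet growth theorem, $w$ extends continuously to $\tilde X$.

Next, let $\gamma$ be a small holomorphic disc in a fibre of $\pi$. Translating it in coordinates gives discs $\gamma_p\to\gamma$ that are not contained in $E$. Since $\rho\circ\gamma$ is constant, (4.2) gives
$$\int_{|t|<1/2}|\nabla_0(w\circ\gamma_p)|^2\le C\int_{|t|<1/2}\Delta_0(\rho\circ\gamma_p)\le C\operatorname{osc}_{|t|<1}(\rho\circ\gamma_p)\longrightarrow0.$$
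Thus $w\circ\gamma$ is constant near $0$. It follows that $w$ is constant on each irreducible component of each fibre. The fibres are connected because $X$ is normal. Since $\pi$ is proper, $w$ descends to a continuous function on $X$.

### Step 4. The action

The extension $\ell:X\to\mathcal L$ is a continuous semi-algebraic section of $l\mapsto l(1)$. Hence it is a homeomorphism onto a closed subset, which is the closure of $\ell(M^0)$.

The group $\mathbb H^*$ acts on $\mathcal L$ by $(ql)(q')=l(q'q)$. It preserves $\ell(M^0)$, so it preserves $\ell(X)$. Thus $q\cdot x=\ell_x(q)$ is a continuous semi-algebraic action on $X$. This proves (1).

Let $q\in\mathrm{Sp}(1)$. The map $q:M\to X$ is a homeomorphism onto an open set. It is holomorphic for the complex structure $q^{-1}iq$ on $M$, because it is smooth and this holds on $M^0$. Its inverse is continuous, and it is holomorphic on the smooth locus. By normality the inverse is holomorphic everywhere. Therefore $q(M)$ consists of smooth points. The other assertions of (2) follow from (4.1) and from their validity on $M^0$.

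Finally, a graded automorphism preserving $\sigma$ and $\rho$ preserves every $\xi_a$. It commutes with the action on $M$, and hence on $X$. This proves (3). ∎

## 5. Real forms

The group $\mathbf A$ is linear algebraic. Its closed subgroup $\mathbf A_c$ is compact, because it preserves the norm $\sup_{\rho\le1}|f|$ on each $R_d$. Let $\mathfrak a_c$ be the Lie algebra of $\mathbf A_c$.

**Lemma 5.1.** *Every element of $\mathbf A$ is uniquely of the form $ke^Z$, with $k\in\mathbf A_c$ and $Z\in\sqrt{-1}\,\mathfrak a_c$.*

*Proof.* Let $a\in\mathbf A$. By Theorem A, $\operatorname{Proj}R$ with its orbifold divisor is a log Fano pair. Both $\log\rho$ and $\log a^*\rho$ define Kähler–Einstein metrics on it.

The uniqueness theorem [BBEGZ, Theorem 5.1] gives a holomorphic one-parameter group of automorphisms of the pair. Its time-one map pulls the first metric back to the second, and its imaginary times preserve the first. Lift this group to $X$ and multiply it by a suitable one-parameter group of dilations. We obtain graded automorphisms $\lambda(t)$, $t\in\mathbb C$, with
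$$\lambda(1)^*\rho=a^*\rho,\qquad\lambda(is)^*\rho=\rho\quad(s\in\mathbb R).$$

We show that $\lambda$ preserves $\sigma$. It multiplies $\sigma^n$ by a character $e^{c_0t}$, which has modulus one for $t=1$ and for $t\in i\mathbb R$. Hence $c_0=0$.

The forms $\lambda(is)^*\sigma$ span a finite-dimensional space of parallel forms, on which $\lambda(i\mathbb R)$ acts unitarily. So there is an orthogonal decomposition
$$\sigma=\sum_{c\in\mathbb R}\sigma_c,\qquad\lambda(t)^*\sigma_c=e^{ct}\sigma_c .$$
For real $t$ put
$$F(t)=|\lambda(t)^*\sigma|_g^2=\sum_ce^{2ct}|\sigma_c|_g^2 .$$
The singular values of $\sigma$ are all equal. By the arithmetic–geometric mean inequality, $\sigma$ has least norm among $(2,0)$-forms with the same $n$-th power. Thus $F\ge F(0)$.

Also $F(-1)=F(0)$, because $\lambda(1)^*g=a^*g$ and $a^*\sigma=\sigma$. The convex function $F$ is therefore constant on $[-1,0]$. So only $c=0$ occurs, and $\lambda$ preserves $\sigma$.

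Hence $a=(a\lambda(-1))\lambda(1)$ has the required form. Uniqueness is that of the polar decomposition in a faithful representation in which $\mathbf A_c$ is unitary. ∎

### Proof of Theorem B

Real structures are the involutions in the coset $j\mathbf A$, and antisymplectic involutions are the involutions in $i\mathbf A$. Let $c$ be $i$ or $j$. It normalizes $\mathbf A$, centralizes $\mathbf A_c$, and preserves $\sqrt{-1}\,\mathfrak a_c$. By Lemma 5.1, every element of $c\mathbf A$ is uniquely $ke^Z$ with $k\in c\mathbf A_c$ and $Z\in\sqrt{-1}\,\mathfrak a_c$.

If $(ke^Z)^2=1$, uniqueness gives $k^2=1$ and $\operatorname{Ad}(k)Z=-Z$. Then
$$ke^Z=e^{-Z/2}\,k\,e^{Z/2}.$$
Thus every involution in $c\mathbf A$ is conjugate to one of the form $c\kappa$ with $\kappa\in\mathbf A_c$. The equation $(c\kappa)^2=1$ is equivalent to $\kappa^2=-1$.

Suppose $k,k'\in c\mathbf A_c$ are conjugate by $k_0e^Z\in\mathbf A$. Then
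$$(k_0^{-1}k'k_0)\,e^Z=e^Zk=k\,e^{\operatorname{Ad}(k^{-1})Z}.$$
Uniqueness gives $k_0^{-1}k'k_0=k$. This proves both bijections.

The unit quaternion $q=(i+j)/\sqrt2$ satisfies $qjq^{-1}=i$ and commutes with $\mathbf A_c$. Therefore $q(j\kappa)q^{-1}=i\kappa$. The remaining assertions follow from Theorem A. ∎

### Proof of Theorem C

By Theorem 1.2, identify $\widehat{\mathcal O}_{Y_{\mathbb C},y}$ with $\widehat R=\prod_dR_d$. Complex conjugation gives an antilinear involution $\eta$ of $\widehat R$.

Normalized volume depends only on the completed local ring and is invariant under conjugation. Its minimizer is unique up to scale [XZ1]. Hence $\eta$ preserves the degree filtration. Let $\eta_0=\operatorname{gr}\eta$, a graded antilinear involution of $R$.

The automorphism $\eta\eta_0$ of $\widehat R$ is the identity on the associated graded ring. It therefore equals $e^D$ for a unique derivation $D$ raising the filtration. Uniqueness gives $\eta_0D\eta_0=-D$, and so
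$$\eta=e^{D/2}\,\eta_0\,e^{-D/2}.$$
Thus $(Y,y)$ is formally isomorphic over $\mathbb R$ to the real form of $(X,o)$ defined by $\eta_0$.

By Artin approximation [Ar, Corollary 2.6], these two pointed real varieties have a common étale neighbourhood with residue field $\mathbb R$. Hence $(Y(\mathbb R),y)$ and $(X^{\eta_0},o)$ are semi-algebraically homeomorphic.

It remains to make $\eta_0$ compatible with $\sigma$. We use the equivariant Moser argument of [Na]. Let $\Omega$ be the finite-dimensional space of closed regular $2$-forms of weight $2$ on $M$. For $\tau\in\Omega$, the ratio $\tau^n/\sigma^n$ is constant. So the symplectic forms are a nonempty Zariski open subset $\Omega^\times$.

Every element of $\Omega$ is $d\mu$ for a regular $1$-form $\mu$ of weight $2$. If $\tau\in\Omega^\times$, then $\mu=\iota_V\tau$ for a degree-zero derivation $V$ of $R$. Thus $d\mu$ is the Lie derivative of $\tau$ along $V$. It follows that every orbit of the graded automorphism group in $\Omega^\times$ is open. As $\Omega^\times$ is connected, there is only one orbit.

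The forms with $\eta_0^*\tau=\bar\tau$ are Zariski dense in $\Omega$, so one of them is symplectic. After conjugating $\eta_0$ by a graded automorphism, we may therefore assume $\eta_0^*\sigma=\bar\sigma$. Theorem B now applies. ∎

## 6. Proof of the Chen–Nadler conjecture

Let $\delta=\eta\theta$ be the compact conjugation, with fixed group $U$ and fixed algebra $\mathfrak u$. Fix a faithful representation of $G$ in which $U$ is unitary. Let $\mathfrak g^h\subset\mathfrak g$ be the closed set of elements with real eigenvalues in it. This set contains $\mathfrak g'$.

**Theorem 6.1.** *There is a continuous circle action $(r_\varphi)$ on $\mathfrak g^h$ commuting with $\mathbb R_{>0}$ and with all automorphisms of $\mathfrak u$. It preserves each $G$-orbit and is real analytic on it. Moreover*
$$r_{\pi/2}\,\delta\,r_{\pi/2}^{-1}=-\mathrm{id}.$$

Following Kronheimer [Kr] and Vergne [Ve], we rotate solutions of Nahm's equations
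$$\dot T_1=-[T_2,T_3],\qquad\dot T_2=-[T_3,T_1],\qquad\dot T_3=-[T_1,T_2],\qquad T_p:[0,\infty)\to\mathfrak u .$$
These equations are invariant under $\mathrm{SO}(3)$. What must be added to the known theory is continuity across different orbits.

Let $\mathcal M$ be the set of solutions with $T_1,T_2\to0$ at infinity. Regard it as a subset of $\mathfrak u^3$ through initial values. Put $A=-iT_1$ and $\beta=T_2+iT_3$. Then
$$\dot\beta=[A,\beta],\qquad\dot A=\tfrac12[\beta,\beta^*].\tag{6.1}$$

We use the following theorem of Kronheimer, Biquard and Kovalev [Kr, Bi1, Ko]; see also the survey [Bie].

> Let $\tau\in\mathfrak u$. Let $s_1,s_2,s_3\in\mathfrak u$ commute with $\tau$ and satisfy $[s_1,s_2]=s_3$ and its cyclic permutations. The moduli space $\mathcal M(\tau,s)$ of solutions asymptotic, up to $U$-conjugacy, to $(0,0,\tau)+s/(t+1)$ is a hyperkähler manifold. The map $T\mapsto\beta(0)$ is a biholomorphism onto the $G$-orbit of $i\tau+s_2+is_3$. The map $T\mapsto T_1(0)$ is, up to a constant factor, a Kähler moment map for $U$.

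Each $\mathcal M(\tau,s)$ is contained in $\mathcal M$. By the Jordan decomposition and the Jacobson–Morozov theorem, every orbit in $\mathfrak g^h$ arises in this way.

**Proposition 6.2.** *The map $\mathcal M\to\mathfrak g^h$, $T\mapsto\beta(0)$, is a homeomorphism.*

*Proof.* For any solution, put $\Psi=\langle T_1,[T_2,T_3]\rangle$. Then
$$\frac d{dt}|T_p|^2=-2\Psi\quad(p=1,2,3),\qquad\dot\Psi=-|\dot T|^2.\tag{6.2}$$
So the functions $|T_p|^2$ are convex and differ by constants. For a bounded solution they are nonincreasing, $\Psi\ge0$, and $\int_0^\infty|\dot T|^2<\infty$.

Every $T\in\mathcal M$ is therefore bounded and satisfies
$$|T_1|=|T_2|.\tag{6.3}$$
By (6.1), the eigenvalues of $\beta(t)$ are constant. Its limit points lie in $i\mathfrak u$, so $\beta(0)\in\mathfrak g^h$. Surjectivity follows from the theorem just quoted.

*Properness.* By (6.3), $\beta(0)$ bounds $T(0)$. So it suffices to show that $\mathcal M$ is closed in $\mathfrak u^3$.

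Every solution in $\mathcal M$ satisfies $|T(t)|\le|T(0)|$. A limit of such solutions is thus a bounded global solution. It satisfies (6.3) and has $\beta(0)\in\mathfrak g^h$. Since $\dot T$ is square integrable, $T$ converges along some sequence of times to a commuting triple $(\tau_1,\tau_2,\tau_3)$.

The element $\tau_2+i\tau_3$ has real eigenvalues, so $\tau_2=0$. Monotonicity and (6.3) now give $T_1,T_2\to0$. Thus $\mathcal M$ is closed.

*Injectivity.* We use Donaldson's convexity argument [Do]. Suppose $(A,\beta)$ and $(A',\beta')$ come from $\mathcal M$ and $\beta(0)=\beta'(0)$. Define operators on matrices by
$$Lp=A'p-pA,\qquad Bp=\beta'p-p\beta .$$
For the Hilbert–Schmidt norm, $L$ is self-adjoint. By (6.1), $\dot B=[L,B]$ and $\dot L=\frac12[B,B^*]$.

Solve $\dot p=Lp$ with $p(0)=1$. Then $p$ is invertible and $Bp=0$ for all $t$. Hence
$$\frac d{dt}|p|^2=2\langle Lp,p\rangle,\qquad\frac{d^2}{dt^2}|p|^2=4|Lp|^2+|B^*p|^2.\tag{6.4}$$
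By the Cauchy–Schwarz inequality, $\log|p|^2$ is convex. Its derivative tends to zero, because $L\to0$. Therefore $|p|^2\le|1|^2$.

Exchanging the two solutions gives $|p^{-1}|^2\le|1|^2$. These two inequalities force all singular values of $p$ to equal $1$. So $|p|^2$ is constant, and (6.4) gives $Lp=0$. Thus $p=1$, $A=A'$ and $\beta=\beta'$.

A continuous proper bijection between these locally compact spaces is a homeomorphism. ∎

*Proof of Theorem 6.1.* Rotations in the $(T_1,T_2)$-plane preserve $\mathcal M$. Transport them to $\mathfrak g^h$ by Proposition 6.2. If $T$ corresponds to $x$, then
$$r_\varphi(x)=\sin\varphi\;T_1(0)+\cos\varphi\;T_2(0)+iT_3(0).$$
This action is continuous. It commutes with automorphisms of $\mathfrak u$. It also commutes with positive dilations, which act on solutions by $T(t)\mapsto cT(ct)$.

Rotation changes $s$ by conjugation with an element of $\exp(\mathbb Rs_3)$, and this element fixes $\tau$. So $r_\varphi$ preserves each $\mathcal M(\tau,s)$, and hence each $G$-orbit.

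The metric on such an orbit is Ricci-flat and Kähler, hence real analytic in holomorphic coordinates. Its moment map $T_1(0)$ is therefore real analytic, and so is $r_\varphi$.

Finally, the maps $\delta$ and $-\mathrm{id}$ correspond respectively to
$$T\mapsto(-T_1,T_2,-T_3),\qquad T\mapsto(T_1,-T_2,-T_3).$$
A quarter turn in the $(T_1,T_2)$-plane conjugates the first to the second. ∎

*Proof of Theorem D.* The circle action preserves $\mathfrak g'$ and commutes with $\theta$ and $K_{\mathbb R}$. Define
$$\alpha_a=r_{a\pi/2}\;\eta\;r_{a\pi/2}^{-1}.$$
Then $\alpha_0=\eta$. Since $\eta=\delta\theta$, Theorem 6.1 gives $\alpha_1=-\theta$. The conjugation $\eta$ fixes $\mathfrak a_{\mathbb R}$, so it preserves every fibre of $\chi$ in $\mathfrak g'$. The stated properties of $\alpha_a$ follow.

The homeomorphism $r_{\pi/2}$ carries the fixed set $\mathfrak g'_{\mathbb R}$ of $\eta$ onto the fixed set $\mathfrak p'$ of $-\theta$. For each $G$-orbit $O\subset\mathfrak g'$, it restricts to a real analytic isomorphism
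$$O\cap\mathfrak g_{\mathbb R}\longrightarrow O\cap\mathfrak p .$$
The tangent spaces of these manifolds at a point $x$ are $[\mathfrak g_{\mathbb R},x]$ and $[\mathfrak k,x]$ respectively. Their connected components are therefore the orbits of the identity components $G_{\mathbb R}^0$ and $K^0$. Since $G_{\mathbb R}=K_{\mathbb R}G_{\mathbb R}^0$ and $K=K_{\mathbb R}K^0$, equivariance under $K_{\mathbb R}$ shows that $G_{\mathbb R}$-orbits map onto $K$-orbits.

Every real nilpotent orbit contains an element $s_2+is_3$ for a triple with $s_2\in\mathfrak u\cap\mathfrak k$ and $s_1,s_3\in\mathfrak u\cap\mathfrak p$ [Se]. The corresponding solution is $T=s/(t+1)$. Hence
$$r_{\pi/2}(s_2+is_3)=s_1+is_3 .$$
Up to a nonzero scalar, this is the Cayley transform defining the Kostant–Sekiguchi correspondence. The two orientations of the circle give its two standard conventions. ∎
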